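\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption}{Assumption A1}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\Nm}{\mathrm{Nm}}

\title{On the smallest simplex of a point set, with a power improvement for Heilbronn's problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

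\begin{document}
\maketitle

\begin{abstract}
Heilbronn's problem asks how to place $n$ points in the cube $[0,1]^d$ so that every simplex they span has a large volume. Random points and modular moment curves both reach a volume of order $n^{-d}$. This exponent was recently beaten in the plane, but for $d\geq 3$ the best improvement we know of is a factor $\log n$, obtained by Lefmann in 2003. A difficulty appears as soon as $d=3$: arithmetic constructions contain many parallelograms, and these are simplices of volume zero.

We prove that in every dimension $d\geq 2$ there is $\eta_d>0$ such that, for all large $n$, some $n$ points of the cube span only simplices of volume at least $n^{-d+\eta_d}$. A congruence condition keeps most determinants away from zero. We then remove all short linear relations at once, using an error-correcting code that is longer than the Gilbert--Varshamov bound guarantees. The proof is self-contained, up to classical theorems of Minkowski and B\'ezout.
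\end{abstract}

\section{Introduction}\label{sec:intro}

For $d\geq 2$, let $\Delta_d(n)$ be the largest $\Delta$ for which there exist $n$ points of $[0,1]^d$, any $d+1$ of which span a simplex of volume at least $\Delta$. Estimating $\Delta_2(n)$ is Heilbronn's triangle problem \cite{Roth}. In higher dimensions, $\Delta_d(n)$ measures how robustly $n$ points can be put in general position. The question also has a meaning in numerical linear algebra, where one looks for many vectors all of whose square subsystems are well conditioned.

There is a natural guess for the answer. A simplex with independent uniform vertices has volume less than $\Delta$ with probability of order $\Delta$. Among $n$ random points, about $n^{d+1}\Delta$ simplices are thus too small, and one can afford to delete a vertex from each of them as long as $\Delta\ll n^{-d}$. The moment curve modulo a prime gives the same exponent \cite{Barequet}. Our main result is that this exponent is wrong in every dimension.

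\begin{theorem}\label{thm:main}
For every $d\geq 2$ there is $\eta_d>0$ such that, for all sufficiently large $n$,
\[
\Delta_d(n)\geq n^{-d+\eta_d}.
\]
One can take $\eta_d\geq d^{-Cd}$, where $C$ is an absolute constant.
\end{theorem}

The case $d=2$ is known \cite{OpenAI}. Our contributions are $(i)$ the case $d\geq 3$, in particular that of tetrahedra in the unit cube, $(ii)$ the use of long nonbinary codes to remove the degenerate simplices, which makes no distinction between odd and even dimensions, and $(iii)$ a short counting argument that is uniform in $d$.

In Section~\ref{sec:background}, we translate the problem into one about integer matrices. In Section~\ref{sec:ingredients}, we derive the two algebraic ingredients of the construction. We assemble them and prove Theorem~\ref{thm:main} in Section~\ref{sec:construction}, deferring two counting arguments to the appendices. Section~\ref{sec:discussion} discusses what remains open.

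\paragraph{Related work}
In the plane, Koml\'os, Pintz and Szemer\'edi \cite{KPS} proved that $\Delta_2(n)\gtrsim n^{-2}\log n$. Barequet \cite{Barequet} obtained $\Delta_d(n)\gtrsim n^{-d}$, and Lefmann \cite{Lefmann} improved this to $n^{-d}\log n$. On the other side, Cohen, Pohoata and Zakharov \cite{CPZ} proved that $\Delta_2(n)\leq n^{-7/6+o(1)}$. Upper bounds in higher dimensions are due to Brass \cite{Brass} and Zakharov \cite{Zakharov}, and are far from the lower bounds.

The closest work to ours is the preprint \cite{OpenAI}, which proves that $\Delta_2(n)\gtrsim n^{-2+\eta}$ for some $\eta>0$. Niedbala Giraudin has since obtained $\eta=1/177022$, as reported in \cite[Section 1.3]{BG}. We only had access to the abstract of \cite{OpenAI}. As we recall its strategy, it encodes a finite field norm in one digit of a determinant, randomizes by a special linear transformation modulo an integer, and uses a second modulus to deal with collinear triples. These ideas should be credited to \cite{OpenAI}, and we do not claim that Section~\ref{sub:labels} is more than a version of the first one in arbitrary dimension.

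The code of Section~\ref{sub:code} is due, up to minor changes, to Yekhanin and Dumer \cite{YD}, following Dumer \cite{Dumer}. Sharper forms of the matrix counts of Section~\ref{sub:counting} are due to Katznelson \cite{Katznelson} and Shparlinski \cite{Shparlinski}. We reprove all that we need from these works.

\paragraph{Notation}
We fix $d\geq 2$ and set $k=d+1$. Vectors are written in bold, $|\cdot|$ is the Euclidean norm, and $|\cdot|_\infty$ is the maximum norm. The constants implicit in $\lesssim$, $\gtrsim$ and $\asymp$, as well as the meaning of ``large'', depend on $d$ only. The covolume of a lattice $\Lambda$ in its linear span is $\det\Lambda$. Finally, $\bbF_q$ is the field with $q$ elements.

\section{Simplices and integer matrices}\label{sec:background}

\subsection{From integer vectors to points of the cube}

For an integer $N\geq 1$, consider the box
\[
\mathcal{B}_N=\{0,\dots,N-1\}^{d}\times\{N,\dots,2N-1\}\subset\bbZ^k .
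\]
It contains exactly one representative of each class of $(\bbZ/N\bbZ)^k$. To $\bu\in\mathcal{B}_N$, we associate the point $\pi(\bu)=(u_1,\dots,u_d)/u_k$ of $[0,1]^d$. Let $U$ be a matrix with columns $\bu_1,\dots,\bu_k\in\mathcal{B}_N$. Dividing each column by its last entry shows that
\begin{equation}\label{eq:volume}
\mathrm{Vol}\big(\mathrm{conv}(\pi(\bu_1),\dots,\pi(\bu_k))\big)\geq\frac{|\det U|}{d!\,(2N)^k}.
\end{equation}
We are thus looking for many vectors of $\mathcal{B}_N$, all of whose determinants are large.

\subsection{Counting lattice points and matrices}\label{sub:counting}

We shall use the following standard estimates, proved in Appendix~\ref{app:counting}.

\begin{lemma}\label{lem:counting}
Let $Y\geq 2$.
\begin{enumerate}
\item If a lattice $\Lambda$ of rank $\rho\leq k$ contains $\rho$ independent vectors of norm at most $Y$, then it has $\lesssim Y^\rho/\det\Lambda$ vectors of norm at most $Y$.
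\item For $0\leq\rho\leq j\leq k$, there are $\lesssim Y^{k\rho}(\log Y)^k$ integer matrices of size $k\times j$ and rank $\rho$ with entries in $[-Y,Y]$.
\item Uniformly in the integer $t\neq 0$, there are $\lesssim Y^{k(k-1)}(\log Y)^k$ integer matrices of size $k\times k$ and determinant $t$ with entries in $[-Y,Y]$.
\end{enumerate}
\end{lemma}

\section{Two algebraic ingredients}\label{sec:ingredients}

Both ingredients rely on norm forms. Recall that, in a basis of $\bbF_{p^a}$ over $\bbF_p$, the norm $\Nm:\bbF_{p^a}\to\bbF_p$ is a homogeneous polynomial of degree $a$ in $a$ variables, whose only zero in $\bbF_p^a$ is the origin.

\subsection{Labels that keep determinants away from the integers}\label{sub:labels}

Let $r$ be a large prime. We call the elements of $\bbF_{r^3}\simeq\bbF_r^3$ \emph{labels}. Our goal is to attach a small cube of $\bbR^k$ to each label, so that vectors with distinct labels have a determinant at distance $\gtrsim 1/r$ from $\bbZ$. The gain in Theorem~\ref{thm:main} will come from the fact that there are many more than $r$ labels.

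\paragraph{An alternating polynomial}
Consider
\[
F(s_1,\dots,s_k)=\prod_{i<j}\Nm(s_j-s_i)\in\bbF_r,
\]
which is nonzero when the labels $s_1,\dots,s_k$ are pairwise distinct. It is a polynomial of degree $3(k-1)$ in the three coordinates of each $s_j$. Since $\Nm$ has odd degree, exchanging two labels changes the sign of this polynomial.

Let $\mathcal{M}$ be the set of the $\binom{3k}{3}$ monomials of degree at most $3(k-1)$ in three variables. The coefficient of $\mu_1(s_1)\cdots\mu_k(s_k)$ in $F$ is an antisymmetric function of $(\mu_1,\dots,\mu_k)\in\mathcal{M}^k$. As $r$ is odd, it vanishes when two of the monomials coincide. Grouping the terms according to the set $\{\mu_1,\dots,\mu_k\}$, we obtain functions $f_{\nu,i}:\bbF_{r^3}\to\{0,\dots,r-1\}$ such that
\begin{equation}\label{eq:expansion}
F(s_1,\dots,s_k)\equiv\sum_{\nu=1}^{J}\det\big(f_{\nu,i}(s_j)\big)_{1\leq i,j\leq k}\pmod r,
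\qquad J=\binom{|\mathcal{M}|}{k}.
\end{equation}
Note that $J$ does not depend on $r$.

\paragraph{Packing the sum into one determinant}
For $1\leq\nu\leq J$, let $a_\nu=\nu+kJ\nu^2$, and define
\[
E(\nu_1,\dots,\nu_k)=a_{\nu_1}+\dots+a_{\nu_{k-1}}-(k-1)a_{\nu_k}.
\]
We claim that $E$ vanishes if and only if $\nu_1=\dots=\nu_k$. Indeed, if $E=0$, then $\sum_{i<k}(\nu_i-\nu_k)$ is a multiple of $kJ$ of absolute value less than $kJ$, so it is zero. It follows that $\sum_{i<k}(\nu_i^2-\nu_k^2)=0$, and the two identities give $\sum_{i<k}(\nu_i-\nu_k)^2=0$. The converse is clear.

Now let $T=r^{k+1}$. To a label $s$, we attach the vector $\mathbf{w}(s)\in\bbR^k$ with coordinates
\[
w_i(s)=\sum_{\nu=1}^J f_{\nu,i}(s)\,T^{a_\nu}\quad(i<k),
\qquad
w_k(s)=\frac1r\sum_{\nu=1}^J f_{\nu,k}(s)\,T^{-(k-1)a_\nu}.
\]
By multilinearity in the rows,
\begin{equation}\label{eq:digits}
\det\big(\mathbf{w}(s_1),\dots,\mathbf{w}(s_k)\big)
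=\frac1r\sum_{\nu_1,\dots,\nu_k}T^{E(\nu_1,\dots,\nu_k)}\det\big(f_{\nu_i,i}(s_j)\big)_{i,j}.
\end{equation}
The terms with $E>0$ contribute an integer, since $r$ divides $T$. Those with $E<0$ contribute at most $J^kk!\,r^{k-1}/T\leq 1/(4r)$ in absolute value. By \eqref{eq:expansion}, those with $E=0$ contribute $F(s_1,\dots,s_k)/r$ modulo $1$. For distinct labels, \eqref{eq:digits} is thus at distance at least $3/(4r)$ from $\bbZ$.

Finally, set $B=(k+1)a_J+2$ and $R=r^B$. The coordinates of $\mathbf{w}(s)$ lie in $[0,Jr^{B-1}]\subset[0,R-1]$. Increasing each entry of the matrix in \eqref{eq:digits} by at most $R^{-k}$ changes its determinant by at most $k\cdot k!/R\leq 1/(4r)$. Taking $Q_s=\mathbf{w}(s)+[0,R^{-k}]^k$, we arrive at the following statement.

\begin{proposition}\label{prop:labels}
There is an integer $B=B(k)\geq 2$ with the following property. For every large prime $r$, and with $R=r^B$, there are cubes $Q_s\subset[0,R]^k$ of side $R^{-k}$, indexed by $s\in\bbF_{r^3}$, such that
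\[
\mathrm{dist}\big(\det(\by_1,\dots,\by_k),\bbZ\big)\geq\frac1{2r}
\]
whenever $\by_j\in Q_{s_j}$ and the labels $s_1,\dots,s_k$ are pairwise distinct.
\end{proposition}

\subsection{Many vectors in general position}\label{sub:code}

Our second ingredient is a large subset of $\bbF_p^m$ in which any $k$ vectors are independent, that is, the columns of a parity-check matrix of a code with minimum distance greater than $k$. A greedy choice gives roughly $p^{m/(k-1)}$ vectors when $m$ is large. We need polynomially more, and we follow \cite{YD}.

Let $e$ be the smallest prime larger than $k!$, so that $2k<e\leq 2\,k!$, and set
\begin{equation}\label{eq:m}
m=1+(k-2)e+\Big\lceil\frac{e}{k-1}\Big\rceil\leq(k-1)e-1.
\end{equation}
Let $p>k$ be a prime, and identify $\bbF_{p^e}$ with $\bbF_p^e$. We cut the $e$ coordinates into blocks of length $k-1$, padding the last block with zeros, and we apply the norm form of $\bbF_{p^{k-1}}$ to each block. This defines a map $\Phi:\bbF_{p^e}\to\bbF_p^{\lceil e/(k-1)\rceil}$ that vanishes only at $0$, and whose components are homogeneous polynomials of degree $k-1$. Consider the injective map
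\[
\psi(x)=\big(1,x,x^2,\dots,x^{k-2},\Phi(x)\big)\in\bbF_p^m,\qquad x\in\bbF_{p^e},
\]
where the first entry is a single coordinate, and each power of $x$ stands for $e$ coordinates.

Suppose that $\sum_{i=1}^k\lambda_i\psi(x_i)=0$, with distinct $x_i\in\bbF_{p^e}$ and a nonzero $\bla\in\bbF_p^k$. Then $\sum_i\lambda_iP(x_i)=0$ for every polynomial $P$ over $\bbF_{p^e}$ of degree at most $k-2$. By Lagrange interpolation, no $\lambda_i$ is zero. Put $z=x_2-x_1$ and $y_i=(x_i-x_1)/z$, so that $y_1=0$, $y_2=1$, and
\begin{equation}\label{eq:system}
\sum_{i=1}^k\lambda_iy_i^{\,j}=0,\qquad j=1,\dots,k-2.
\end{equation}
We view \eqref{eq:system} as a system in the $k-2$ unknowns $y_3,\dots,y_k$, with coefficients in $\bbF_p$. At our solution, its Jacobian determinant is
\[
(k-2)!\;\lambda_3\cdots\lambda_k\prod_{3\leq i<i'\leq k}(y_{i'}-y_i)\neq 0.
\]
By B\'ezout's theorem, a square polynomial system has at most as many nonsingular solutions, over an algebraic closure, as the product of its degrees. Here this product is $(k-2)!$. The Frobenius map permutes these solutions, and the orbit of ours has size $1$ or $e$, because $e$ is prime. Since $e>(k-2)!$, all the $y_i$ belong to $\bbF_p$.

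Now pick a component $\Phi_\nu$ with $\Phi_\nu(z)\neq0$. On $\bbF_p$, the map $y\mapsto\Phi_\nu(x_1+yz)$ is a polynomial of degree $k-1$ with leading coefficient $\Phi_\nu(z)$. Combining $\sum_i\lambda_i\Phi_\nu(x_i)=0$ with $\sum_i\lambda_i=0$ and \eqref{eq:system}, we get $\sum_i\lambda_iy_i^{k-1}=0$. Thus $\bla$ is in the kernel of the Vandermonde matrix of the distinct elements $y_1,\dots,y_k$, a contradiction. Lifting the image of $\psi$ to the integers gives the next result.

\begin{proposition}\label{prop:code}
For every prime $p>k$, there is a set $\calX\subset\{0,\dots,p-1\}^m$ of cardinality $p^e$, any $k$ distinct elements of which are linearly independent modulo $p$.
\end{proposition}

\section{A random configuration with no small simplex}\label{sec:construction}

The construction involves four primes, which we collect in Assumption A1. They exist by Bertrand's postulate.

\begin{assumption}
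The integer $n$ is large. With $B$, $e$ and $m$ as in Section~\ref{sec:ingredients}, we let $A=2k^3B$ and $\theta=1/(A(m+k+1))$. The primes $p$, $r$, $h$ and $q$ lie, respectively, between one and two times
\[
(2n)^{1/e},\qquad p^{\theta},\qquad r^{A},\qquad\big(n^{d}h^{1-k}r^{-2}\big)^{1/k}.
\]
We write $R=r^B$ and $N=hq$. The cubes $Q_s$ and the set $\calX$ are those of Propositions~\ref{prop:labels} and~\ref{prop:code}.
\end{assumption}

Under Assumption A1, we have $2n\leq|\calX|\lesssim n$, and
\begin{equation}\label{eq:sizes}
h\geq R^{2k^3},\qquad h^{m+k+1}\asymp p,\qquad N^k\asymp\frac{n^dh}{r^2},\qquad q^k\asymp\frac{p^{(k-1)e}}{h^{k-1}r^2}.
\end{equation}
In particular, $q^k\gtrsim p^{(k-1)e-1}$. Since $e>2k$, this exponent is larger than $k^2$, so that
\begin{equation}\label{eq:qlarge}
q>k!\,p^k>khp.
\end{equation}
The inequality $e>2k$ also gives $m+k+1\geq k^2$, whence $h^{k^2}\lesssim p$.

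\subsection{The construction}

We draw the following objects independently.
\begin{itemize}
\item For each $\bx\in\calX$, a uniform label $s_\bx\in\bbF_{r^3}$, and then a uniform vector $\bl_\bx$ in $\bbZ^k\cap h^{1/k}Q_{s_\bx}$.
\item A uniform matrix $G\in\mathrm{SL}_k(\bbF_h)$.
\item A uniform matrix $\Gamma$ of size $k\times m$ over $\bbF_q$.
\end{itemize}
By the Chinese remainder theorem, there is for each $\bx\in\calX$ a unique $\bu_\bx\in\mathcal{B}_N$ such that
\begin{equation}\label{eq:def}
\bu_\bx\equiv G\bl_\bx\pmod h,\qquad\bu_\bx\equiv\Gamma\bx\pmod q.
\end{equation}

Fix distinct $\bx_1,\dots,\bx_k\in\calX$, and let $U$ and $L$ be the matrices with columns $\bu_{\bx_j}$ and $\bl_{\bx_j}$. The two congruences in \eqref{eq:def} play different roles.

Modulo $h$, we have $\det U\equiv\det L$. Moreover, $\det L=h\det(\by_1,\dots,\by_k)$ with $\by_j\in Q_{s_{\bx_j}}$. By Proposition~\ref{prop:labels},
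\begin{equation}\label{eq:margin}
|\det U|\geq\frac h{2r}\quad\text{whenever the labels $s_{\bx_1},\dots,s_{\bx_k}$ are pairwise distinct.}
\end{equation}

To understand $U$ modulo $q$, note that the matrix with columns $\bx_1,\dots,\bx_k$ has a $k\times k$ minor that is nonzero modulo $p$. This minor is a nonzero integer of absolute value at most $k!\,p^k<q$. The $\bx_j$ are thus independent over $\mathbb{Q}$ and over $\bbF_q$, and
\begin{equation}\label{eq:uniform}
U\bmod q\ \text{ is uniform on $\bbF_q^{k\times k}$, and independent of $G$, $L$ and the labels.}
\end{equation}

\subsection{Removing degenerate tuples}

We call \emph{short relation} an identity $\sum_{j=1}^k\lambda_j\bu_{\bx_j}=0$, with distinct $\bx_j\in\calX$ and $\bla\in\bbZ^k$ such that $0<|\bla|_\infty\leq h$. Although \eqref{eq:uniform} says that each $k$-tuple looks uniform modulo $q$, most realizations contain no short relation at all.

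\begin{proposition}\label{prop:short}
Under Assumption A1, the probability that there is a short relation tends to $0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Given a short relation, let $\bz=\sum_j\lambda_j\bx_j\in\bbZ^m$. Then $\bz\neq0$ by independence of the $\bx_j$, while $|\bz|_\infty\leq khp$ and $\Gamma\bz\equiv0\pmod q$. By \eqref{eq:qlarge}, any nonzero $\bz$ with $|\bz|_\infty\leq khp$ is nonzero modulo $q$, so it lies in the kernel of $\Gamma$ with probability $q^{-k}$. We take a union bound over the vectors $\bz$, rather than over the tuples. By \eqref{eq:m} and \eqref{eq:sizes}, the probability of a short relation is at most
\[
\frac{(2khp+1)^m}{q^k}\lesssim\frac{h^{m+k-1}r^2}{p^{(k-1)e-m}}\leq\frac{h^{m+k-1}r^2}{p}\lesssim\frac{r^2}{h^2},
\]
which tends to $0$.
\end{proof}

Dependencies among fewer than $k$ vectors are rare enough for a crude bound. By \eqref{eq:uniform}, $k-1$ given columns of $U$ take any given value with probability at most $q^{-k(k-1)}$. Let $Z_1$ be the number of $(k-1)$-tuples of distinct elements of $\calX$ whose vectors $\bu_\bx$ are dependent over $\mathbb{Q}$. The second point of Lemma~\ref{lem:counting} and \eqref{eq:sizes} give
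\begin{equation}\label{eq:Z1}
\bbE[Z_1]\lesssim n^{k-1}\,\frac{N^{k(k-2)}(\log N)^k}{q^{k(k-1)}}
=\frac{n^d\,h^{k(k-1)}(\log N)^k}{N^k}
\lesssim h^{k^2}(\log n)^k=o(n),
\end{equation}
where we used $h^{k^2}\lesssim p\lesssim n^{1/e}$.

\subsection{Removing the remaining small determinants}

We say that a $k$-tuple of distinct elements of $\calX$ is \emph{bad} if its matrix $U$ satisfies the three conditions
\[
|\det U|<\frac h{2r},\qquad
\mathrm{rank}\,U\geq k-1,\qquad
U\bla\neq0\ \text{ for all $\bla\in\bbZ^k$ with $0<|\bla|_\infty\leq h$}.
\]

\begin{proposition}\label{prop:bad}
Under Assumption A1, each $k$-tuple is bad with probability
\[
\lesssim\frac{h}{r^3}\,\frac{(\log N)^k}{N^k}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:bad}. For comparison, a determinant spread evenly over an interval of length $N^k$ would be smaller than $h/(2r)$ with probability of order $h/(rN^k)$. Proposition~\ref{prop:bad} saves a factor $r^2$, up to logarithms.

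\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z_2$ be the number of bad tuples. By Proposition~\ref{prop:bad} and \eqref{eq:sizes},
\[
\bbE[Z_2]\lesssim n^{k}\,\frac{h}{r^3}\,\frac{r^2}{n^dh}\,(\log n)^k=\frac{n(\log n)^k}{r}=o(n),
\]
since $r\asymp n^{\theta/e}$. By \eqref{eq:Z1}, Markov's inequality and Proposition~\ref{prop:short}, there is a realization with $Z_1+Z_2\leq n$ and no short relation. We delete from $\calX$ one element of each tuple counted by $Z_1$ or $Z_2$. At least $n$ elements remain.

Consider any $k$ of the remaining elements. Their matrix $U$ has rank at least $k-1$, its columns satisfy no short relation, and the tuple is not bad. Hence $|\det U|\geq h/(2r)$. In particular, the remaining points $\pi(\bu_\bx)$ are distinct. By \eqref{eq:volume} and \eqref{eq:sizes}, all the simplices they span have volume
\begin{equation}\label{eq:final}
\gtrsim\frac{h}{rN^k}\asymp\frac{r}{n^d}\asymp n^{-d+\theta/e}.
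\end{equation}
The theorem follows with $\eta_d=\theta/(2e)$. Finally, $J\leq(3k)^{3k}$, $B=(k+1)(J+kJ^3)+2$, $e\leq2\,k!$ and $m\leq ke$, so that $\eta_d\geq d^{-Cd}$ for an absolute constant $C$.
\end{proof}

\subsection{Slabs and condition numbers}

The same point sets answer two neighboring questions.

\begin{corollary}
Let $d\geq2$ and let $n$ be large.
\begin{enumerate}
\item There are $n$ points in $[0,1]^d$, no $d+1$ of which lie in a slab of width $n^{-d+\eta_d}$.
\item There are $n$ unit vectors in $\bbR^{d+1}$, any $d+1$ of which form a matrix with smallest singular value at least $n^{-d+\eta_d}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $n$ of the points constructed above, whose simplices have volume $\gtrsim n^{-d+2\eta_d}$ by \eqref{eq:final}. The first claim holds because a slab of width $w$ meets the cube in a set of volume $\lesssim w$. For the second, append a coordinate $1$ to each point and normalize. All determinants are then $\gtrsim n^{-d+2\eta_d}$ in absolute value, and all singular values are at most $\sqrt k$.
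\end{proof}

\section{Summary and discussion}\label{sec:discussion}

We have shown that $\Delta_d(n)$ exceeds $n^{-d}$ by a power of $n$ in every dimension. We close with informal comments, which play no role in the proof.

The code cannot simply be replaced by independent residues modulo $q$. Take $d=3$. The first congruence in \eqref{eq:def} confines the vectors to a set with a small sumset. By the Cauchy--Schwarz inequality, the relation $\bu_1+\bu_2=\bu_3+\bu_4$ then has a probability far above the bound of Proposition~\ref{prop:bad}. Sieving by further congruences only shrinks the sumset, and unlike collinear triples, parallelograms cannot be ruled out by convexity. One has to select the $n$ vectors jointly. In a group of order $q^k$, random selection and deletion avoid a $k$-term relation for about $q^{k/(k-1)}$ elements, and \eqref{eq:sizes} asks for polynomially more. The inequality $m<(k-1)e$ in \eqref{eq:m} provides exactly this surplus.

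We have not tried to optimize $\eta_d$, which is extremely small, and the true exponent of $\Delta_d(n)$ remains unknown for every $d\geq2$. Most of the loss comes from the number of determinants in \eqref{eq:expansion} and from the extension degree $e$. It would be interesting to know whether $\eta_d$ can be bounded below independently of $d$. Another open direction concerns convex hulls of more than $d+1$ points, such as quadrilaterals in the plane, for which our argument gives no improvement over random constructions.

\appendix

\section{Proof of Proposition~\ref{prop:bad}}\label{app:bad}

Fix the tuple, with its matrices $U$ and $L$. Let $K\subset\bbF_h^k$ be the kernel of $L$ modulo $h$, and let $c=\dim K$. We first condition on the labels and on $L$, and we write $\bbP_L$ for the conditional probability. The matrix $GL$ is then uniform on the orbit $\mathcal{O}$ of $L\bmod h$ under left multiplication by $\mathrm{SL}_k(\bbF_h)$. By \eqref{eq:uniform}, every integer matrix $U_0$ satisfies
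\begin{equation}\label{eq:atom}
\bbP_L(U=U_0)\leq\frac{1}{q^{k^2}|\mathcal{O}|}.
\end{equation}

\paragraph{The case $c=0$}
Here $|\mathcal{O}|=|\mathrm{SL}_k(\bbF_h)|\gtrsim h^{k^2-1}$. At most one integer $t$ with $|t|<h/(2r)$ is congruent to $\det L$ modulo $h$, and it is not zero. If the tuple is bad, then $\det U=t$. By \eqref{eq:atom} and the third point of Lemma~\ref{lem:counting},
\begin{equation}\label{eq:c0}
\bbP_L(\text{bad})\lesssim\frac{N^{k(k-1)}(\log N)^k}{q^{k^2}h^{k^2-1}}=h\,\frac{(\log N)^k}{N^k}.
\end{equation}

\paragraph{The case $c\geq1$}
Two matrices with kernel $K$ differ by left multiplication by an invertible matrix. Its determinant can be adjusted to $1$ on a complement of the image, since $c\geq1$. Thus $\mathcal{O}$ consists of all the matrices with kernel $K$, and
\[
|\mathcal{O}|=\prod_{i=0}^{k-c-1}(h^k-h^i)\gtrsim h^{k(k-c)}.
\]
Assume that the tuple is bad. Then $\det U$ is a multiple of $h$ of absolute value less than $h$, so $U$ has rank exactly $k-1$. Let $\bla$ be a primitive integer vector spanning its kernel. We have $|\bla|_\infty>h$ by the definition of a bad tuple, $|\bla|_\infty\lesssim N^{k-1}$ by Cramer's rule, and $\bla\bmod h\in K$. Moreover, the rows of $U$ belong to the lattice
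\[
\Lambda=\big\{\bv\in\bbZ^k:\ \langle\bv,\bla\rangle=0\ \text{ and }\ \bv\bmod h\in K^\perp\big\}.
\]
The lattice $\bbZ^k\cap\bla^\perp$ has covolume $|\bla|$. Being primitive, it reduces modulo $h$ onto the whole hyperplane orthogonal to $\bla$, in which $K^\perp$ has codimension $c-1$. Hence $\det\Lambda=|\bla|\,h^{c-1}$.

The rows of $U$ have norm at most $2kN$, and $k-1$ of them are independent. By the first point of Lemma~\ref{lem:counting}, the number of possible matrices $U$ for a given $\bla$ is
\[
\lesssim\Big(\frac{N^{k-1}}{|\bla|\,h^{c-1}}\Big)^{k}.
\]
For $Y\geq h$, at most $h^c(3Y/h)^k$ integer vectors with $|\bla|_\infty\leq Y$ reduce to an element of $K$. Summing over dyadic ranges, the sum of $|\bla|^{-k}$ over the admissible $\bla$ is $\lesssim h^{c-k}\log N$. This is the step that requires $|\bla|_\infty>h$. Together with \eqref{eq:atom}, we obtain
\begin{equation}\label{eq:c1}
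\bbP_L(\text{bad})\lesssim\frac{N^{k(k-1)}\,h^{-k(c-1)}\,h^{c-k}\log N}{q^{k^2}\,h^{k(k-c)}}=h^{c}\,\frac{\log N}{N^k}.
\end{equation}

\paragraph{Averaging over $L$}
By \eqref{eq:margin}, a bad tuple has two equal labels, an event of probability at most $k^2/r^3$. Combining this with \eqref{eq:c0} and \eqref{eq:c1} gives
\begin{equation}\label{eq:average}
\bbP(\text{bad})\lesssim\frac{(\log N)^k}{N^k}\Big(\frac h{r^3}+\sum_{j=2}^kh^j\,\bbP(c=j)\Big).
\end{equation}
It remains to bound the sum. The entries of $L$ lie in $[0,M]$, where $M=h^{1/k}R$. Since $h^{1/k}\geq R^{2k^2}$, the minors of $L$ of order at most $k-1$ have absolute value at most $(k-1)!\,M^{k-1}<h$. They vanish modulo $h$ only if they are zero. Consequently, if $c=j\geq2$, then $L$ has rank $k-j$ over $\mathbb{Q}$.

Each cube $h^{1/k}Q_s$ has side $h^{1/k}R^{-k}\geq2$, so it contains $\gtrsim hR^{-k^2}$ integer points. The columns of $L$ being independent, $L$ takes any given value with probability $\lesssim(R^{k^2}/h)^k$. By the second point of Lemma~\ref{lem:counting}, for $j\geq2$,
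\[
h^j\,\bbP(c=j)\lesssim h^j\,\frac{R^{k^3}}{h^k}\,M^{k(k-j)}(\log M)^k\lesssim R^{k^3+k^2}(\log h)^k\lesssim\frac h{r^3}.
\]
The last step uses $h\asymp R^{2k^3}$ and $R\geq r^2$. Plugging this into \eqref{eq:average} concludes the proof.\qed

\section{Proof of Lemma~\ref{lem:counting}}\label{app:counting}

For the first point, every vector in the span of $\Lambda$ is within distance $\rho Y$ of $\Lambda$. The Voronoi cells, in this span, of the lattice vectors of norm at most $Y$ thus lie in a ball of radius $(\rho+1)Y$. They have disjoint interiors and volume $\det\Lambda$, which gives the bound.

For the second point, we may assume that $\rho\geq1$. To a matrix of rank $\rho$, we associate the lattice $\Lambda$ of all integer vectors in its row space. This lattice contains $\rho$ independent vectors of norm at most $kY$. By the first point, $\lesssim(Y^\rho/\det\Lambda)^k$ matrices share the same $\Lambda$.

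Let $\bb_1,\dots,\bb_\rho\in\Lambda$ be independent vectors realizing the successive minima. They determine $\Lambda$, and they have norm at most $kY$. Minkowski's second theorem states that $|\bb_1|\cdots|\bb_\rho|\lesssim\det\Lambda$. Since $j\leq k$, the number of matrices is
\[
\lesssim Y^{k\rho}\sum_\Lambda(\det\Lambda)^{-k}
\lesssim Y^{k\rho}\Big(\sum_{\bb\in\bbZ^j,\ 0<|\bb|\leq kY}|\bb|^{-k}\Big)^{\rho}
\lesssim Y^{k\rho}(\log Y)^{k}.
\]

For the third point, fix the first $k-1$ rows, which must be independent. If $\bv_0$ and $\bv$ are two last rows that give the determinant $t$, then $\bv-\bv_0$ gives the determinant $0$. Choosing one $\bv_0$ for each possible system of first rows, we inject our matrices into the set of integer matrices of rank $k-1$ with entries in $[-2Y,2Y]$. The second point then applies.\qed

\begin{thebibliography}{99}

\bibitem{Barequet}
G. Barequet. A lower bound for Heilbronn's triangle problem in $d$ dimensions. \emph{SIAM J. Discrete Math.} 14 (2001).

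\bibitem{BG}
K. Bhowmick and K. K. Gottwald. On the Motzkin--Schmidt strip problem. arXiv:2612.09811 (2026).

\bibitem{Brass}
P. Brass. An upper bound for the $d$-dimensional analogue of Heilbronn's triangle problem. \emph{SIAM J. Discrete Math.} 19 (2005).

\bibitem{CPZ}
A. Cohen, C. Pohoata and D. Zakharov. Lower bounds for incidences. \emph{Invent. Math.} 240 (2025).

\bibitem{Dumer}
I. Dumer. Nonbinary double-error-correcting codes designed by means of algebraic varieties. \emph{IEEE Trans. Inform. Theory} 41 (1995).

\bibitem{Katznelson}
Y. R. Katznelson. Integral matrices of fixed rank. \emph{Proc. Amer. Math. Soc.} 120 (1994).

\bibitem{KPS}
J. Koml\'os, J. Pintz and E. Szemer\'edi. A lower bound for Heilbronn's problem. \emph{J. London Math. Soc.} 25 (1982).

\bibitem{Lefmann}
H. Lefmann. On Heilbronn's problem in higher dimension. \emph{Combinatorica} 23 (2003).

\bibitem{OpenAI}
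OpenAI. A power improvement in the Heilbronn triangle lower bound. Preprint, github.com/openai/math (September 2026).

\bibitem{Roth}
K. F. Roth. On a problem of Heilbronn. \emph{J. London Math. Soc.} 26 (1951).

\bibitem{Shparlinski}
I. E. Shparlinski. Some counting questions for matrices with restricted entries. \emph{Linear Algebra Appl.} 432 (2010).

\bibitem{YD}
S. Yekhanin and I. Dumer. Long nonbinary codes exceeding the Gilbert--Varshamov bound for any fixed distance. \emph{IEEE Trans. Inform. Theory} 50 (2004).

\bibitem{Zakharov}
D. Zakharov. An upper bound for Heilbronn's triangle problem in higher dimensions. arXiv:2211.15715 (2022).

\end{thebibliography}
\end{document}
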